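\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Density of quadratic points on abelian surfaces}
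\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every geometrically simple abelian surface over a field $k$ of characteristic zero is a quotient of the Jacobian of a hyperelliptic curve $y^2=f(x)$ defined over $k$, whatever the degree of its polarization. The same holds for all abelian surfaces outside two explicit families, and an example shows that some exception is necessary. Over a number field it follows that quadratic points are dense on the surface, that rational points are dense on its Kummer surface, and that the rank over the maximal abelian extension is infinite, as Frey and Jarden asked. For geometrically simple surfaces with irreducible $2$-torsion, we also show that the Kummer surface has the Hilbert property over the ground field.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian surface over a number field $k$. Its \defi{density degree set} $\delta(A/k)$ consists of those $d\in\nn$ such that $A$ has a Zariski dense set of closed points of degree $d$ \cite{VV}. Berg, Fu, Gazaki, Porzio, Rawson and Vogt \cite[Theorem 1.4]{BFGPRV} proved that $\nn_{\geq 3}\subseteq\delta(A/k)$ when $A$ is $k$-isogenous to a principally polarized surface, and that $2\in\delta(A/k)$ when $A$ is $k$-isogenous to a Jacobian. Their constructions start from the curves of genus $1$ or $2$ that a principal polarization provides. As they observe, a $k$-isogeny class need not contain a principally polarized surface.

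Degree $2$ is the most delicate case in their work, and it is tied to two older problems. The first is the density of $k$-points on the Kummer surface $\Kum(A)$, which amounts to finding quadratic twists of $A$ with dense rational points. The second is the question of Frey and Jarden \cite{FJ} whether a nonzero abelian variety has infinite rank over the maximal abelian extension $k^{\mathrm{ab}}$. We settle these problems for all abelian surfaces outside the following two families.

\begin{defn}
An abelian surface $A$ over a field $k$ of characteristic zero is \defi{exceptional} if
\begin{enumerate}
\item[(E1)] $A$ is geometrically isogenous to the square of an elliptic curve with complex multiplication, or equivalently has geometric Picard number $4$; or
\item[(E2)] $A$ is $k$-isogenous to the kernel of the trace map $\Res_{K/k}E_K\to E$, for an elliptic curve $E/k$ and a cubic field extension $K/k$.
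\end{enumerate}
\end{defn}

An exceptional surface is geometrically isogenous to a square. In particular, no geometrically simple surface is exceptional. Our main result is geometric. By a \defi{hyperelliptic curve over $k$} we mean a smooth projective geometrically integral curve with a degree $2$ map to $\pp^1_k$; a double cover of a pointless conic does not qualify.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic zero. Every non-exceptional abelian surface over $k$ is a quotient, over $k$, of the Jacobian of a hyperelliptic curve over $k$.
\end{thm}

\subsection{Applications to algebraic points}

\begin{thm}\label{thm:arith}
Let $A$ be a non-exceptional abelian surface over a number field $k$.
\begin{enumerate}
\item[(i)] The $k$-points of $\Kum(A)$ are Zariski dense, and $\delta(\Kum(A)/k)=\nn$.
\item[(ii)] We have $2\nn\subseteq\delta(A/k)$.
\item[(iii)] For infinitely many $d\in k^\times/k^{\times2}$, the quadratic twist $A^d$ has Zariski dense $k$-points.
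\item[(iv)] The rank of $A$ is infinite over the compositum of the quadratic extensions of $k$, and hence over $k^{\mathrm{ab}}$.
\end{enumerate}
\end{thm}

Corvaja and Zannier \cite[Appendix 1]{CZ} asked whether Kummer surfaces with dense rational points have the \defi{Hilbert property}, that is, whether their rational points form a set that is not thin. Our constructions give the following answer.

\begin{thm}\label{thm:HP}
Let $A$ be a geometrically simple abelian surface over a number field $k$ such that the Galois module $A[2]$ is irreducible. Then $\Kum(A)$ has the Hilbert property over $k$.
\end{thm}

\begin{remark}
Theorem~\ref{thm:main} is false for some surfaces of type (E1); see Proposition~\ref{prop:counter}. It holds for some surfaces of type (E2), including the surface without a principal polarization in its isogeny class from \cite[Remark 7.4]{BFGPRV}; see Example~\ref{ex:cubic}. We do not know whether Theorem~\ref{thm:arith} holds for all exceptional surfaces, and we prove nothing new about points of odd degree on $A$.
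\end{remark}

\subsection{Earlier work}
After a finite extension of $k$, rational points on $\Kum(A)$ become dense \cite{BT}, and the Hilbert property holds \cite{GM}; Xu \cite{Xu} recently extended the latter to generalized Kummer varieties. Over $k$ itself, the results on Kummer surfaces have relied on explicit curves. For Jacobians one uses the genus $2$ curve. For products and quadratic Weil restrictions of elliptic curves, apart from the $j$-invariants $0$ and $1728$, one uses a curve found by Mestre and by Kuwata and Wang \cite{Mes,KW,IL}. The Hilbert property is due to Demeio \cite{Dem} for products with dense rational points, and to Gvirtz-Chen and Huang \cite{GH} for Jacobians. For the Frey--Jarden question see also \cite{RW,SY}, which treat certain Jacobians and certain modular abelian varieties. Holmes and Pannekoek \cite{HP} obtain density results for Kummer varieties under the Parity Conjecture.

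Our starting point comes from the theory of Seshadri constants. Bauer and Szemberg \cite[Appendix]{Bau98} used Pell's equation to produce very singular curves on complex abelian surfaces. In Picard number one, Bauer \cite[\S6]{Bau99} showed that there is a unique irreducible such curve and that it descends to a rational curve on the Kummer surface; see also Roulleau and Sarti \cite{RS}. Uniqueness makes this curve Galois stable, and we show by a parity argument that the rational curve is then $\pp^1_k$.

In higher Picard number, the Galois group may permute several such curves. This is the main difficulty. We show that their configuration forces arithmetic conditions on the degree of the polarization. The Hasse--Minkowski theorem then yields a genus one fibration on $\Kum(A)$ over $k$, and a discriminant computation shows that its Jacobian has positive rank.

\subsection{Outline}
Section~\ref{sec:background} collects facts on Kummer surfaces and treats two cases by direct constructions. Section~\ref{sec:negative} studies negative curves on the blow-up of $A$ at the origin. Section~\ref{sec:fibration} constructs the fibration. Theorems~\ref{thm:main} and~\ref{thm:arith} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:HP} in Section~\ref{sec:HP}. Section~\ref{sec:exceptional} discusses the exceptional surfaces.

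\subsection{Notation}
The field $k$ has characteristic zero, $G$ is its absolute Galois group, and a bar denotes base change to $\bar k$. The words \emph{stable} and \emph{invariant} refer to $G$. We write $\rho$ for the rank of $\NS(\bar A)$, and $A[2]$ for $A[2](\bar k)$. A \defi{$k$-rational curve} is the image of a nonconstant $k$-morphism from $\pp^1_k$. We say that $A$ \defi{has property (H)} if it is a quotient of the Jacobian of a hyperelliptic curve over $k$. Having property (H) and being exceptional both depend only on the $k$-isogeny class.

\section{Background and first cases}\label{sec:background}

\subsection{Kummer surfaces}
Let $X=\Kum(A)$ be the minimal resolution of $A/\pm1$. Let $\beta\colon\hat A\to\bar A$ be the blow-up of $A[2]$, and let $\pi\colon\hat A\to\bar X$ be the quotient map. For $p\in A[2]$, denote the corresponding $(-2)$-curve on $\bar X$ by $E_p$. The curve $E_0=\pp(T_0A)$ is isomorphic to $\pp^1_k$. Thus $X(k)\neq\emptyset$, and so
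\[N:=\NS(\bar X)^G=\Pic X.\]
For $\eta\in\NS(\bar A)$ put $H_\eta=\pi_*\beta^*\eta$. We use the following results of Nikulin \cite{Nik}; see also \cite[Chapter 14, \S3.3]{Huy}.
\begin{enumerate}
\item[(K1)] The map $\eta\mapsto H_\eta$ identifies $\NS(\bar A)$ with the orthogonal complement of the $E_p$ in $\NS(\bar X)$, and it multiplies the intersection form by $2$.
\item[(K2)] The class $\frac12\sum_{p\in S}E_p$ is integral if and only if $S$ is empty, an affine hyperplane, or all of $A[2]$.
\item[(K3)] A K3 surface contains at most $16$ disjoint smooth rational curves. If it contains $16$, then their sum is divisible by $2$, and the double cover branched along them is a blown-up abelian surface.
\end{enumerate}
Every $r\in\NS(\bar X)$ can be written as
\begin{equation}\label{eq:coords}
r=\tfrac12H_\eta-\sum_p c_pE_p,\qquad \eta=\beta_*\pi^*r\in\NS(\bar A),\qquad 2c_p=r\cdot E_p.
\end{equation}
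We call $p\mapsto r\cdot E_p \bmod 2$ the \defi{parity function} of $r$. If $\eta$ is divisible by $2$, then the parity function is affine linear, by (K2).

Recall also that the isotropic lines in $\NS(\bar A)_\bQ$ correspond bijectively to the elliptic subgroups of $\bar A$, and that a class of positive square on $\bar A$ is ample up to sign.

\begin{lemma}\label{lem:criterion}\hfill
\begin{enumerate}
\item The surface $A$ has property \textup{(H)} if and only if there are a hyperelliptic curve $C$ over $k$, with involution $\iota$, and a $k$-morphism $\phi\colon C\to A$ such that $\phi\circ\iota=-\phi$ and $\phi(C)$ lies in no translate of a proper abelian subvariety of $\bar A$.
\item If $A$ is simple over $k$ and $X$ contains a $k$-rational curve other than the $E_p$, then $A$ has property \textup{(H)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\phi$, the induced homomorphism $\Jac C\to A$ is surjective. Conversely, given a surjection $h\colon\Jac C\to A$, take $\phi(P)=h([P-\iota P])$.

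For (2), pull back the double cover $A\to A/\pm1$ to $\pp^1_k$ and normalize. The resulting curve $C$ is geometrically integral, because $\bar A$ contains no rational curve. The image of $\Jac C$ is a nonzero abelian subvariety of $A$ defined over $k$, so it is $A$.
\end{proof}

\subsection{Products and Weil restrictions}
The next result is essentially that of \cite{Mes,KW,IL}. We include a proof that is valid over any $k$.

\begin{prop}\label{prop:split}
Suppose that $\rho\leq3$ and that $\bar A$ has a stable set of one or two elliptic subgroups. Then $A$ has property \textup{(H)}.
\end{prop}

\begin{proof}
Up to isogeny, $A$ is the Weil restriction of an elliptic curve over a quadratic \'etale $k$-algebra $K$. Then $\bar A$ is the product of two curves $y_i^2=f_i(x_i)=x_i^3+a_ix_i+b_i$, $i=1,2$. Since $\rho\leq3$, neither $(a_1,a_2)$ nor $(b_1,b_2)$ is $(0,0)$. Set
\[x_1=\frac{u^6b_1-b_2}{u^2(a_2-u^4a_1)},\qquad x_2=u^2x_1,\qquad y_2=u^3y_1 .\]
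Then $f_2(x_2)=u^6f_1(x_1)$, so these formulas define a map from the $u$-line to $\bar A/\pm1$. They are unchanged if we exchange the two indices and replace $u$ by $1/u$. The map therefore descends to the norm one torus of $K$, whose compactification is $\pp^1_k$.

If $x_1$ were constant, comparing coefficients would give $b_2=0$. Then $a_2\neq0$, so $x_1=0$ and $b_1=0$, which is excluded. By symmetry $x_2$ is also nonconstant. We thus obtain a hyperelliptic curve $C$ over $k$ and a map $\phi\colon C\to A$ with $\phi\circ\iota=-\phi$.

If $\phi(C)$ lay in a translate of an elliptic curve, then $dx_2/y_2=c\,dx_1/y_1$ for a constant $c\neq0$, that is, $dx_2/dx_1=cu^3$. This is impossible, because $x_1$ and $x_2$ are even functions of $u$. Now apply Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Polarizations of square self-intersection}
The pencil in the next proof is the one studied by Barth \cite{Bar}.

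\begin{prop}\label{prop:square}
Suppose that $A$ is simple over $k$ and $\rho\leq3$. If there is an invariant class $L\in\NS(\bar A)$ such that $L^2$ is a nonzero square, then $A$ has property \textup{(H)}.
\end{prop}

\begin{proof}
We may take $L$ primitive and ample. It has type $(1,2s^2)$ for some $s$, and the kernel $K(L)$ of the polarization is isomorphic to $(\bZ/2s^2\bZ)^2$. The subgroup $2sK(L)$ is stable, has order $s^2$, and is isotropic for the commutator pairing. So $L$ descends to the quotient by this subgroup \cite[\S23]{Mum}, and we may assume that $L^2=4$. Put $K=K(L)\cong(\bZ/2\bZ)^2$.

We first show that no irreducible curve $D$ has $L\cdot D=1$. By the Hodge index theorem, such a curve has $D^2=0$, so it is a translate of an elliptic subgroup. Two such curves $D,D'$ that are not translates of each other would satisfy $(D+D')^2\geq2$ and $L\cdot(D+D')=2$, against the same theorem. The elliptic subgroup would therefore be unique, hence stable, which contradicts simplicity.

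It follows, again by the Hodge index theorem, that an effective divisor of class $L$ is either integral or a sum $D+D'$ of two elliptic curves with $D\cdot D'=2$. A line bundle of class $L$ defines a pencil. This pencil has no fixed component, since an elliptic curve on $\bar A$ does not move in a linear system. Its base scheme has length $4$ and is preserved by $K$, so it is a reduced coset of $K$. Hence exactly one line bundle of class $L$ has base locus $K$.

Any two members of its pencil meet transversally at the points of $K$ and nowhere else. Taking tangent lines at $0$ identifies the pencil with $\pp(T_0\bar A)$. The resulting map $\bar A\dashrightarrow\pp(T_0\bar A)$ commutes with $G$ and with $-1$. It therefore induces an elliptic fibration $X\to\pp^1_k$. The curves $E_p$ with $p\in K$ are sections, and the other $E_p$ are vertical.

We claim that the invariant divisor $u=\sum_{p\in K}E_p-4E_0$ has infinite order on the generic fiber. Suppose not. Then $u$ lies in the subspace $V\subseteq\NS(\bar X)_\bQ$ spanned by the vertical curves. Translation by $K$ preserves $V$. For a nontrivial character $\chi$ of $K$, put $u_\chi=\sum_{p\in K}\chi(p)E_p$. Since $u=-\sum_{\chi\neq1}u_\chi$, each $u_\chi$ lies in $V$.

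As $u_\chi^2\neq0$, some vertical curve has nonzero intersection with $u_\chi$. It is not one of the $E_p$, and it does not come from an integral member, since such a member passes once through each point of $K$. So it comes from a component of a reducible member $D_\chi+D'_\chi$. Each of the two components contains two base points, and the nonzero intersection forces these pairs to be the two cosets of $\ker\chi$.

For $\chi\neq\psi$, each of $D_\chi,D_\chi'$ therefore has intersection number $1$ with each of $D_\psi,D'_\psi$. So the three classes $D_\chi-D'_\chi$ are orthogonal to each other and to $L$, and each has square $-4$. This gives $\rho\geq4$, a contradiction.

The fibration thus has infinitely many sections over $k$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Negative curves on the blow-up at the origin}\label{sec:negative}

Let $\tilde A$ be the blow-up of $\bar A$ at $0$, with exceptional curve $e$, and put $\Lambda=\NS(\tilde A)=\NS(\bar A)\oplus\bZ e$. A \defi{negative curve} is an irreducible curve on $\tilde A$ of negative self-intersection.

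If $r=\eta-ye\in\Lambda$ has square $-1$, then $H_\eta-yE_0$ has square $-2$ on $\bar X$. By Riemann--Roch, this class or its negative is effective. Pulling back to $\hat A$ and pushing down to $\tilde A$, we find that
\begin{equation}\label{eq:effective}
\text{if $r\in\Lambda$ and $r^2=-1$, then $2r$ or $-2r$ is effective.}
\end{equation}

\subsection{Classification}
The dichotomy in the next lemma appears in \cite[Proposition 1.3]{BS}. We also need the incidences with $A[2]$.

\begin{lemma}\label{lem:negative}
Let $C\neq e$ be a negative curve, of class $\eta-ye$. Its image $R\subset\bar X$ is a smooth rational curve, and one of the following holds.
\begin{enumerate}
\item[(a)] We have $C^2=-4$, the class of $C$ is divisible by $2$, and $y\equiv2\pmod4$. The curve $R$ meets no $E_p$ with $p\neq0$.
\item[(b)] We have $C^2=-1$ and $y$ is odd. There is a subgroup $K_C\subset A[2]$ of order $4$ such that, for $p\neq0$, the number $R\cdot E_p$ is $1$ if $p\in K_C$ and $0$ otherwise.
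\end{enumerate}
\end{lemma}

\begin{proof}
The involution $-1$ acts trivially on $\Lambda$, so it preserves $C$. Hence $\pi^*R$ is the strict transform of $C$. Put $n_p=R\cdot E_p$. Then $n_0=y$, and for $p\neq0$ the integer $n_p$ is the multiplicity of $C$ at $p$. Thus
\[2R^2=C^2-\sum_{p\neq0}n_p^2<0.\]
So $R$ is a $(-2)$-curve, and $\sum_{p\neq0}n_p^2=C^2+4\leq3$.

By (K2), the set $S=\{p: n_p\text{ odd}\}$ meets every affine hyperplane in an even number of points. So $S$ has even size and its elements sum to zero. As $S$ has at most three nonzero elements, it is either empty or a subgroup of order $4$. The second possibility gives (b).

If $S$ is empty, then $y$ is even and $n_p=0$ for $p\neq0$. The class $\frac12H_\eta=R+\frac y2E_0$ is then integral, so $\eta=2\eta'$ by (K1). Finally $\eta'^2=(y/2)^2-1$ is even, so $y/2$ is odd.
\end{proof}

\begin{coroll}\label{cor:stable}
If some negative curve other than $e$ is stable, then $X$ contains a $k$-rational curve other than the $E_p$.
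\end{coroll}

\begin{proof}
The curve $R$ is a smooth curve of genus $0$ over $k$, so it suffices to find a line bundle of odd degree on it. In case (a), the class $\frac12\sum_pE_p\in\Pic X$ has degree $y/2$ on $R$. In case (b), the divisor $\sum_{p\neq0}E_p$ has degree $3$.
\end{proof}

\begin{lemma}\label{lem:orthogonal}
Let $h\in\Lambda_\bR$ be nef with $h^2>0$. The irreducible curves orthogonal to $h$ are negative and pairwise disjoint. There are at most $\rho$ of them, and at most one is of type \textup{(a)}.
\end{lemma}

\begin{proof}
The space $h^\perp$ is negative definite of dimension $\rho$. By Lemma~\ref{lem:negative}, each negative curve is a positive multiple of a vector of $\Lambda$ of square $-1$. Distinct negative curves are not proportional, and two non-proportional integral vectors of square $-1$ in a negative definite space are orthogonal. This proves all but the last claim. Two disjoint curves of type (a), together with the $E_p$ for $p\neq0$, would give $17$ disjoint smooth rational curves on $\bar X$, against (K3).
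\end{proof}

The following is the argument of Bauer and Szemberg.

\begin{lemma}\label{lem:pell}
Let $L\in\NS(\bar A)$ be ample, with $L^2$ not a square. Then there is a real $t>0$ such that $h=L-te$ is nef, $h^2>0$, and $h$ is orthogonal to a negative curve other than $e$.
\end{lemma}

\begin{proof}
Let $t>0$ be maximal with $L-te$ nef. Choose positive integers $a,b$ with $b^2-L^2a^2=1$. The class $aL-be$ has square $-1$ and is positive on the nef class $L$, so twice it is effective by \eqref{eq:effective}. Hence $t\leq aL^2/b<\sqrt{L^2}$, and $h^2>0$. Since $h$ is not ample, the Nakai criterion for real classes \cite[Theorem 2.3.18]{Laz} gives a curve orthogonal to $h$. This curve is not $e$, because $h\cdot e=t$.
\end{proof}

\subsection{Surfaces without a stable negative curve}

\begin{prop}\label{prop:structure}
Suppose that $A$ is simple over $k$ and $\rho\leq3$. Suppose also that no invariant class in $\NS(\bar A)$ has self-intersection a nonzero square, and that $e$ is the only stable negative curve. Then:
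\begin{enumerate}
\item There is a Galois orbit of $j\in\{2,3\}$ pairwise disjoint curves $C_i=\eta_i-ye$ of type \textup{(b)}.
\item We have $\NS(\bar A)^G=\bZ L$ with $L$ ample, and $L^2\in j(jy^2-1)\,\bQ^{\times2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:pell} to an invariant ample class. The class $h$ is invariant, so it is orthogonal to the whole orbit of the curve that the lemma provides. This orbit has at least two elements, and Lemma~\ref{lem:orthogonal} gives (1).

We have $\eta_i^2=y^2-1$, and $\eta_i\cdot\eta_l=y^2$ for $i\neq l$. So the $\eta_i$ are linearly independent, and the invariant class $\sum\eta_i$ has square $j(jy^2-1)$. It remains to prove that $\NS(\bar A)^G$ has rank one.

Suppose not. Since $G$ permutes the $\eta_i$ transitively, this rank is at most $\rho-j+1$. So $j=2$, $\rho=3$, and the rank is $2$. Write
\[\Lambda=M\oplus\bZ C_1\oplus\bZ C_2\]
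as an orthogonal sum. The lattice $M$ has signature $(1,1)$, and $G$ acts trivially on it because $\Lambda^G$ has rank $3$.

The lattice $M$ is anisotropic. Indeed, a nonzero isotropic vector $\mu-se\in M$ would give an invariant class $\mu$ with $\mu^2=s^2$. This is excluded by hypothesis if $s\neq0$, and by simplicity if $s=0$. By Pell's equation, $M$ has an isometry $g$ whose eigenvalues are positive and irrational. Extend $g$ to $\Lambda$ by fixing $C_1$ and $C_2$. It commutes with $G$. We will show that it preserves the ample cone.

Let $\mathcal P\subset\Lambda_\bR$ be the component of the positive cone that contains the ample classes. The hyperplanes $r^\perp$, for $r\in\Lambda$ with $r^2=-1$, are locally finite in $\mathcal P$. They contain no ample class, by \eqref{eq:effective}. They cover the boundary of the ample cone in $\mathcal P$, by Lemma~\ref{lem:negative}. So the ample cone is one of the chambers into which these hyperplanes divide $\mathcal P$, and its walls correspond to the negative curves. The isometry $g$ permutes the chambers.

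Let $h'\in\mathcal P\cap M_\bR$ be nef. It is invariant and orthogonal to $C_1$ and $C_2$. It is not orthogonal to $e$, by Lemma~\ref{lem:orthogonal}, since $e\cdot C_1=y\neq0$. If it were orthogonal to any other curve, then it would also be orthogonal to a different conjugate of that curve, giving $4>\rho$ curves. So $C_1$ and $C_2$ are the only curves orthogonal to $h'$. By local finiteness, all classes of $M_\bR$ near $h'$ are nef, and $h'-\varepsilon(C_1+C_2)$ is ample for small $\varepsilon>0$.

The nef classes thus form an open and closed subset of the connected set $\mathcal P\cap M_\bR$. This subset contains $h$, so it also contains $gh$. For small $\varepsilon$, both $h-\varepsilon(C_1+C_2)$ and its image $gh-\varepsilon(C_1+C_2)$ are ample. Hence $g$ preserves the ample cone.

It follows that $g(e)$ is proportional to a negative curve. This curve is stable, since $g(e)$ is invariant. The component of $e$ in $M$ is $e+yC_1+yC_2$, which is nonzero, and $g$ fixes no nonzero vector of $M$. So the curve is not $e$. This contradicts the hypothesis.
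\end{proof}

\section{A genus one fibration of positive rank}\label{sec:fibration}

In this section we assume that $A$ is not exceptional, that $\bar A$ has no stable set of one or two elliptic subgroups, and that conclusions (1) and (2) of Proposition~\ref{prop:structure} hold. We keep the notation of that proposition.

\subsection{The degree of the polarization}

\begin{lemma}\label{lem:degree}
The valuation $v_2(L^2)$ is odd, and $L^2\notin3\,\bQ_3^{\times2}$. Moreover, $v_\ell(L^2)$ is odd for some prime $\ell\geq13$.
\end{lemma}

\begin{proof}
Put $m=2y^2-1$ if $j=2$, and $m=(3y^2-1)/2$ if $j=3$. Since $y$ is odd, $m\equiv1\pmod4$. Up to squares, $L^2$ is $2m$ if $j=2$ and $6m=3(3y^2-1)$ if $j=3$. The first two assertions follow.

We claim that $m$ is not a square. If $j=2$, the stable plane spanned by $\eta_1$ and $\eta_2$ has determinant $-m$. For $m$ a square it would contain two isotropic lines, giving a stable pair of elliptic subgroups.

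If $j=3$, put $\lambda=\sum\eta_i$. Then $\lambda^2=6m$, and $\eta_i-\lambda/3$ is orthogonal to $\lambda$ and has square $-2/3$. For $m$ a square, the classes
\[\frac{\lambda}{3\sqrt m}+\eta_i-\frac\lambda3\qquad(i=1,2,3)\]
would be isotropic. They would give a Galois orbit of three elliptic subgroups, one of which, say $B$, is defined over a cubic extension $K/k$. The natural map $\Res_{K/k}B\to A$ is surjective. Let $E$ be the identity component of its kernel. The inclusion of $E$ corresponds to an isogeny $E_K\to B$, so $\Res_{K/k}E_K$ is isogenous to $E\times A$. Then $A$ would be of type (E2). This proves the claim.

The integer $j$ is a nonzero square modulo every prime dividing $m$. So these primes are $\pm1$ modulo $8$ if $j=2$, and $\pm1$ modulo $12$ if $j=3$. The only such prime below $13$ is $7$ in the first case and $11$ in the second. The squarefree part of $m$ is greater than $1$ and is $1$ modulo $4$, so it is neither $7$ nor $11$. It therefore has a prime factor $\ell\geq13$.
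\end{proof}

Here is the main result of this section.

\begin{prop}\label{prop:fibration}
Suppose in addition that $A[2]$ has no stable subgroup of order $2$ or $8$. Then there is a genus one fibration $X\to\pp^1_k$ such that $E_0$ is horizontal and the Jacobian of the generic fiber has a $k(t)$-point of infinite order.
\end{prop}

We make this additional assumption for the rest of the section. It implies that every nonempty stable subset of $A[2]\setminus\{0\}$ has at least three elements, since otherwise the sum of its elements would be a nonzero invariant point. It also implies that every invariant affine linear function on $A[2]$ is constant.

\subsection{Choosing an isotropic class}
The curves $C_i$ are disjoint, so the subgroups $K_{C_i}$ meet pairwise only in $0$. Their $3j$ nonzero points, and the remaining $15-3j$ nonzero points, form a partition
\[A[2]\setminus\{0\}=S_6\sqcup S_9\]
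into stable sets of sizes $6$ and $9$. Put $\Sigma_n=\sum_{p\in S_n}E_p$. Let $W\subseteq N_\bQ$ be the space with orthogonal basis $H_L,E_0,\Sigma_6,\Sigma_9$. The squares of these vectors are $2L^2$, $-2$, $-12$ and $-18$.

\begin{lemma}\label{lem:isotropic}
There is a nonzero $F\in N$ with $F^2=0$ such that $r\cdot F\neq0$ for every $r\in N$ with $r^2=-2$.
\end{lemma}

\begin{proof}
The form $a^2+6b^2+c^2$ is isotropic over $\bQ_p$ for all primes $p\neq3$. Over $\bQ_3$ it represents every square class except that of $3$. By Lemma~\ref{lem:degree} and the Hasse--Minkowski theorem, it represents $L^2$ over $\bQ$. Thus $W$ is isotropic. We choose an isotropic vector $F\in N\cap W$, taking it orthogonal to $\Sigma_9$ if this is possible. Suppose that $r\in N$ satisfies $r^2=-2$ and $r\cdot F=0$.

\emph{Step 1: $r$ lies in $W$.} Write $r$ as in \eqref{eq:coords}, with $\eta\in\bZ L$. If $\eta$ is an even multiple of $L$, the parity function of $r$ is affine linear and invariant, hence constant. Let $r_0\in N$ be the sum of the images of the $C_i$. By Lemma~\ref{lem:negative}, its parity function is $1$ on one of $S_6,S_9$ and $0$ on the other. So $r_0$ corresponds to an odd multiple of $L$. Therefore either $r$ or $r+r_0$ has constant parity function. In both cases, $c_p-c_q\in\bZ$ whenever $p$ and $q$ lie in the same $S_n$.

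Write $r=r_W+r'$ with $r_W\in W$ and $r'\in W^\perp$. If $r'\neq0$, then $p\mapsto c_p$ is nonconstant on some $S_n$. Its level sets are stable, so each has at least three elements. Writing $\bar c$ for its mean on $S_n$, we get
\[-r'^2\geq2\sum_{p\in S_n}(c_p-\bar c)^2=\frac2n\sum_{\{p,q\}\subset S_n}(c_p-c_q)^2\geq\frac{2\cdot3(n-3)}n\geq3.\]
Also $r_W^2\leq0$, because $r_W$ is orthogonal to $F$. This contradicts $r^2=-2$. So $r\in W$.

\emph{Step 2: $r$ does not lie in $W$.} Both $r$ and $\Sigma_9/3$ have square $-2$. By Witt's theorem, their orthogonal complements in $W$ are isometric. The first contains $F$, so the second is isotropic too. By our choice, $F\cdot\Sigma_9=0$.

Choose $w\in W$ orthogonal to $\Sigma_9$ such that $F,\Sigma_9,w$ is a basis of $F^\perp\cap W$. Modulo squares, the determinant of $W$ equals both $-6L^2$ and $18w^2$. So $w^2\in-3L^2\,\bQ^{\times2}$.

Write $r=\alpha\Sigma_9+\gamma w+\epsilon F$. For $p\in S_9$ we have $r\cdot E_p=\frac19\,r\cdot\Sigma_9=-2\alpha$, so $\alpha\in\frac12\bZ$. The equation $-2=-18\alpha^2+\gamma^2w^2$ now forces $\alpha=0$. Hence $6L^2$ is a square, which contradicts the last assertion of Lemma~\ref{lem:degree}.
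\end{proof}

\subsection{Proof of Proposition~\ref{prop:fibration}}
Take $F$ as in Lemma~\ref{lem:isotropic}, primitive and in the closure of the positive cone.

\emph{Step 1: we may assume that $F$ is nef.} We use the equivariant reflections of Bright, Logan and van Luijk \cite{BLvL}. If $F$ is not nef, then $F\cdot R<0$ for some $(-2)$-curve $R$. Let $D$ be the sum of the conjugates of $R$. Then $D$ is effective and $F\cdot D<0$, so $D^2<0$. Hence $R\cdot(D-R)\leq1$.

So the conjugates of $R$ are either pairwise disjoint, or grouped into mutually disjoint pairs that meet once. Let $s_1,\dots,s_n$ be the conjugates in the first case, and the sums of the pairs in the second. These are orthogonal effective classes of square $-2$, permuted by $G$. The product of the reflections in the $s_i$ commutes with $G$, so it preserves $N$ and the property in Lemma~\ref{lem:isotropic}. It sends $F$ to $F+\sum(F\cdot s_i)s_i$, which has smaller positive degree against a fixed ample class. After finitely many such steps $F$ is nef.

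A primitive nef class of square zero on a K3 surface is the fiber class of a genus one fibration \cite[Chapter 2, Proposition 3.10]{Huy}. Since $F\in\Pic X$, we get a fibration $X\to\pp^1_k$. The curve $E_0$ is horizontal by Lemma~\ref{lem:isotropic}.

\emph{Step 2: the rank is positive.} Let $\ell$ be as in Lemma~\ref{lem:degree}. The space $N_\bQ$ has an orthogonal basis consisting of $H_L$ and the sums $\sum_{p\in O}E_p$, where $O$ runs over the Galois orbits in $A[2]$. There are at most six orbits, each of size at most $9$. So the space
\[Q=(F^\perp\cap N_\bQ)/\bQ F\]
has dimension at most $5$, and its determinant has odd $\ell$-adic valuation.

Let $\Gamma$ be the image of $G$ in the isometry group of $\NS(\bar X)$. It is a finite subgroup of $\mathrm{GL}_\rho(\bZ)\times\mathrm{GL}_4(\mathbb F_2)$ with $\rho\leq3$, so its order is prime to $\ell$.

Let $\mathcal R\subset\NS(\bar X)/\bZ F$ be generated by the components of the geometric fibers. It is an orthogonal sum of root lattices, one for each reducible fiber. Suppose that $\ell$ divides its discriminant. Then there is a fiber of type $I_n$ with $\ell\mid n$. The Euler numbers of the fibers sum to $24$, so $n=\ell$ and this fiber is unique, hence stable. The group $\Gamma$ acts on the $\ell$-gon of its components through a group of order at most $2$. There are thus at least $(\ell+1)/2\geq7$ orbits of components, and their sums span a subspace of $Q$ of dimension at least $6$. This is impossible.

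So $\mathcal R\otimes\bZ_\ell$ is unimodular. The same holds for $\mathcal R^\Gamma\otimes\bZ_\ell$, which is an orthogonal direct summand since $\ell\nmid|\Gamma|$. The determinant of $\mathcal R^\Gamma\otimes\bQ$ therefore has even $\ell$-adic valuation, and so $\mathcal R^\Gamma\otimes\bQ\neq Q$. Choose $D\in N\cap F^\perp$ whose image lies outside this subspace. No nonzero multiple of $D$ is linearly equivalent to a vertical divisor. Thus $D$ restricts to a degree zero class of infinite order on the generic fiber.\qed

\section{Hyperelliptic curves, twists and ranks}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that $A$ is not exceptional and does not have property (H). The same is then true of every surface $A'$ that is $k$-isogenous to $A$.

By Proposition~\ref{prop:split}, $\bar A'$ has no stable set of one or two elliptic subgroups. In particular $A'$ is simple over $k$. By Proposition~\ref{prop:square}, Corollary~\ref{cor:stable} and Lemma~\ref{lem:criterion}, it satisfies the hypotheses of Proposition~\ref{prop:structure}. So $\NS(\bar A')^G=\bZ L'$, and $v_2(L'^2)$ is odd by Lemma~\ref{lem:degree}.

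Let $B\subset A[2]$ be a stable subgroup, and take $A'=A/B$. The pullback of $L'$ to $A$ is $nL$ for some $n$, so $n^2L^2=|B|\cdot L'^2$. Both $v_2(L^2)$ and $v_2(L'^2)$ are odd. Hence $|B|$ is neither $2$ nor $8$.

Proposition~\ref{prop:fibration} therefore applies to $A$. Translation by the point of infinite order is a birational self-map $\tau$ of $X$ over $k$, and it is an automorphism because $X$ is a K3 surface. The curve $E_0$ meets the geometric generic fiber in a nonempty finite set, which no translation of infinite order can preserve. So the $k$-rational curves $\tau^n(E_0)$, $n\in\bZ$, are pairwise distinct. By Lemma~\ref{lem:criterion}, $A$ has property (H). This is a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:arith}}
We use only that $A$ has property (H). Let $\phi\colon C\to A$ be as in Lemma~\ref{lem:criterion}, and put $Y_n=[n]\phi(C)$ for $n\geq1$.

Each $Y_n$ has geometric genus at least $2$, so the degree of $C\to Y_n$ is bounded by the Riemann--Hurwitz formula. The degree of the cycle $[n]_*\phi_*C$ grows like $n^2$. So there are infinitely many distinct curves $Y_n$. Their images in $X$ are $k$-rational curves, and so $X(k)$ is dense. Up to this point, $k$ could be any field of characteristic zero.

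The normalization of $Y_n$ is a double cover of $\pp^1_k$, so it has maps to $\pp^1_k$ of every even degree. By Hilbert's irreducibility theorem, $Y_n$ has infinitely many points of each even degree, and its image in $X$ has infinitely many points of each degree. Letting $n$ vary, as in \cite[Lemma 2.14]{BFGPRV}, we obtain (i) and (ii).

Write $C$ as $y^2=f(x)$. The map $\phi$ defines a $k(x)$-point $P$ on the quadratic twist $A^{f}$. No nonzero $\alpha\in\End_k(A)$ kills $P$, because $\phi(C)$ generates $A$. By N\'eron's theorem \cite[\S11.1]{Ser}, the specialization map $A^f(k(x))\to A^{f(t)}(k)$ is injective for all $t\in k$ outside a thin set. For such $t$, no nonzero element of $\End_k(A^{f(t)})=\End_k(A)$ kills $P_t$. By Poincar\'e reducibility, $\bZ P_t$ is Zariski dense.

For each $d\in k^\times$, the set of $t$ with $f(t)\in dk^{\times2}$ is thin. So infinitely many square classes occur, which proves (iii). Points on distinct twists lie in distinct Galois eigenspaces of $A(\bar k)\otimes\bQ$, and (iv) follows.\qed

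\section{The Hilbert property}\label{sec:HP}

In this section $k$ is a number field. A \defi{cover} is a finite surjective morphism of degree at least $2$ whose source is normal and geometrically integral. The Hilbert property for $X$ says that, for any finitely many covers $Z_i\to X$, the $k$-points of $X$ that lift to no $Z_i(k)$ are dense. We use the following theorem of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier.

\begin{thm}[{\cite[Theorem 1.3]{CDJLZ}}]\label{thm:CDJLZ}
Let $Y$ be an abelian variety over $k$ and let $\Omega\subseteq Y(k)$ be a Zariski dense subgroup. Given finitely many ramified covers of $Y$, there is a coset of a finite index subgroup of $\Omega$ none of whose points lifts to a $k$-point of any of the covers.
\end{thm}

A \defi{Kummer structure} on $X$ is a stable set $\mathcal E$ of $16$ disjoint smooth rational curves on $\bar X$. Write $U_{\mathcal E}$ for their complement. By (K3) and the equality $N=\Pic X$, a Kummer structure defines double covers $Y^d\dashrightarrow X$, indexed by $d\in k^\times/k^{\times2}$. They are quadratic twists of each other, and each $Y^d$ is a torsor under an abelian surface. Every point of $U_{\mathcal E}(k)$ lifts to some $Y^d(k)$. The next lemma follows \cite{GH} and the proof of \cite[Theorem 2.5]{Xu}.

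\begin{lemma}\label{lem:avoid}
Let $Z_i\to X$ be finitely many covers. Suppose that $x\in U_{\mathcal E}(k)$ lifts to a point $P\in Y^d(k)$, that $Y^d(k)$ is dense, and that $x$ lifts to none of those $Z_i$ that are \'etale over $U_{\mathcal E}$. Then the $k$-points of $X$ that lift to no $Z_i$ are dense.
\end{lemma}

\begin{proof}
Make $Y=Y^d$ an abelian surface with origin $P$. The preimage $V\subset Y$ of $U_{\mathcal E}$ is the complement of $16$ geometric points, and $V\to U_{\mathcal E}$ is \'etale. Let $Z_i'$ be the normalization of $Y$ in $Z_i\times_XV$.

If $Z_i$ is \'etale over $U_{\mathcal E}$, then $Z_i'\to Y$ is \'etale by purity, and it has no $k$-point above the origin. For $M$ sufficiently divisible, its pullback by $[M]$ is constant. So no point of $\Omega=MY(k)$ lifts to $Z_i'(k)$.

If $Z_i$ is not \'etale over $U_{\mathcal E}$, then $Z'_i\to Y$ is ramified. The covering involution permutes its geometric components transitively, so all of them are ramified. Components over $k$ that are not geometrically integral have no $k$-points, by normality. Apply Theorem~\ref{thm:CDJLZ} to $\Omega$ and the remaining components. The resulting coset is dense in $Y$.
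\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HP}]
Fix finitely many covers of $X$. Let $\mathcal Z$ be the set of those that are \'etale over $U=X\setminus\bigcup E_p$. It suffices to find a dense set of $k$-points that lift to no member of $\mathcal Z$. Indeed, $A$ has only finitely many torsion points of degree at most $2$. So one of these points comes from a nontorsion point of some $A^d(k)$. This group is then dense, because $A$ is geometrically simple, and Lemma~\ref{lem:avoid} applies.

We first locate the ramification of a cover $Z\in\mathcal Z$. Write $A(\bC)=\bC^2/\Pi$. The fundamental group of $U(\bC)$ is the group of maps $z\mapsto\pm z+\lambda$ with $\lambda\in\Pi$. A small loop around $E_p$ is conjugate to $z\mapsto2\tilde p-z$, where $\tilde p\in\frac12\Pi$ lifts $p$. The quotient by the loops indexed by a nonempty set $S\subseteq A[2]$ is $A[2]/\langle p-q:p,q\in S\rangle$. Consequently:
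\begin{equation}\label{eq:span}
\text{if $S$ spans $A[2]$ affinely, then $Z$ is ramified over $E_p$ for some $p\in S$.}
\end{equation}

No invariant class of $\NS(\bar A)$ has self-intersection a nonzero square. Otherwise there would be an invariant polarization $L$ of type $(1,2s^2)$, and $K(L)[2]$ would be a stable subgroup of order $4$. For the same reason, no negative curve of type (b) is stable. So either a negative curve of type (a) is stable, or Propositions~\ref{prop:structure} and~\ref{prop:fibration} apply.

\emph{Case 1: a curve of type \textup{(a)} is stable.} Its image $R$ in $\tilde A/\pm1$ avoids the $15$ nodes. Multiplication by $2$ induces a morphism $\bar X\to\tilde A/\pm1$, which is \'etale of degree $16$ away from the nodes and maps each $E_p$ to $E_0$. Since $R$ is simply connected, its preimage is a Kummer structure $\mathcal E$ that contains no $E_p$.

By (K1) and Witt cancellation in $\NS(\bar X)_\bQ$, the associated abelian surface has the same rational N\'eron--Severi space as $\bar A$. This space is anisotropic, so the surface is geometrically simple. The curve $E_0$ supplies infinitely many points of $U_{\mathcal E}(k)$. Each lifts to a point $P\in Y^d(k)$ for some $d$. Let $\iota$ be the covering involution. The class of $P-\iota P$ is a point of degree at most $2$ on the Albanese variety of $Y^1$, so it is torsion for only finitely many $P$. Hence some $Y^d(k)$ is dense.

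By \eqref{eq:span}, no member of $\mathcal Z$ is \'etale over $U_{\mathcal E}$. Lemma~\ref{lem:avoid}, applied to $\mathcal E$ and $\mathcal Z$, gives the required dense set.

\emph{Case 2: there is a fibration as in Proposition~\ref{prop:fibration}.} Let $S$ be the set of $p$ such that $E_p$ is horizontal. It is stable and contains $0$. It also contains a nonzero point, since otherwise the fiber class would be a combination of $H_L$ and $E_0$, and $L^2$ would be a square. By irreducibility, $S$ spans $A[2]$ affinely.

By \eqref{eq:span}, each $Z\in\mathcal Z$ is ramified over a horizontal curve. The components of the geometric generic fiber of $Z\to\pp^1$ are conjugate, so they are all ramified covers of a genus one curve, and have genus at least $2$. By Faltings' theorem, $Z_t(k)$ is finite for all but finitely many $t\in\pp^1(k)$.

On the other hand, apply N\'eron's theorem after base change to $E_0\cong\pp^1_k$. It shows that, for infinitely many $x\in E_0(k)$, the Jacobian of the fiber through $x$ has positive rank. These fibers have infinitely many $k$-points, and they give the required dense set.
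\end{proof}

\section{Exceptional abelian surfaces}\label{sec:exceptional}

Products of two elliptic curves of $j$-invariant $0$ are treated in \cite[Proposition 4.6]{BFGPRV} under the Parity Conjecture. The next result shows that no construction valid over all fields can cover them.

\begin{prop}\label{prop:counter}
Let $k=\bQ(a,b)$ be a rational function field, and let $A$ be the product of the curves $y^2=x^3+a$ and $y^2=x^3+b$. Then the $k$-points of $\Kum(A)$ are not Zariski dense. In particular, $A$ does not have property \textup{(H)}.
\end{prop}

\begin{proof}
We may replace $k$ by $\bC(a,b)$. Let $X_0$ be the complex Kummer surface obtained by setting $a=b=1$. Then $\Kum(A)$ is the twist of $X_0$ by the action of $\mu_6\times\mu_6$ and the extension $\bC(a^{1/6},b^{1/6})/k$. A $k$-point is therefore an equivariant rational map $\mathbb A^2\dashrightarrow X_0$.

Since $X_0$ is not unirational, the closure of the image is a point or a rational curve, and it is preserved by $\mu_3\times\mu_3$. This group does not act faithfully on $\pp^1$. So the image lies in the fixed locus of a nontrivial element of $\mu_3\times\mu_3$. The union of these fixed loci is a proper closed subset of $X_0$, and its twist contains all $k$-points. The last assertion follows from the proof of Theorem~\ref{thm:arith}(i).
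\end{proof}

For surfaces of type (E2) we have a sufficient condition.

\begin{prop}\label{prop:cubic}
Let $E\colon y^2=x^3+ax+b$ be an elliptic curve over $k$ without complex multiplication. Let $K/k$ be a cubic field extension, and let $A$ be the kernel of $\Res_{K/k}E_K\to E$. If the conic
\[\{\theta\in K:\ \Tr\theta=0,\ \Tr\theta^2=-2a\}\]
has a $k$-point, then $A$ has property \textup{(H)}.
\end{prop}

\begin{proof}
The conic is smooth because $a\neq0$. For $\theta$ on it we have $\theta^3+a\theta+b=N_{K/k}(\theta)+b$. So the three conjugates of $\theta$ give three points of $E$ on the horizontal line $y=\sqrt{N_{K/k}(\theta)+b}$, and these points sum to zero. This defines a nonconstant map from the conic to $A/\pm1$. The surface $A$ is simple over $k$, because a $3$-cycle preserves no line in the standard rational representation of $S_3$. Now apply Lemma~\ref{lem:criterion}.
\end{proof}

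\begin{example}\label{ex:cubic}
Take $E\colon y^2+y=x^3-x^2$ over $\bQ$ and $K=\bQ(\zeta_7)^+$. By \cite[Remark 7.4]{BFGPRV}, the surface $A$ is not $\bQ$-isogenous to a principally polarized surface. The short Weierstrass equation of $E$ has $a=-1/3$. The field $K$ is generated by a root $\xi$ of $x^3-x^2+1/7$, and $\theta=\xi-1/3$ lies on the conic. So $A$ has property (H), and all the conclusions of Theorem~\ref{thm:arith} hold for it.
\end{example}

\end{document}
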